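# Rapid Landau damping is non-generic below the Gevrey-3 threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Vlasov–Poisson equation on $\mathbb T\times\mathbb R$ with data in a weighted Sobolev space of order at least 3, or in a Gevrey space of order greater than 3. We prove that for Baire-generic nonnegative data, the density fluctuation is not $O(t^{-p})$ for any $p>3$. No smallness or stability assumption is made. In particular, in every dimension, rapid Landau damping fails for arbitrarily small smooth perturbations of the Maxwellian. The range of Gevrey exponents is optimal.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\sigma=\pm1$. We study
$$\partial_tf+v\partial_xf+E\partial_vf=0,\qquad \partial_xE=\sigma(\rho-\bar\rho),\qquad \int_{\mathbb T}E\,dx=0,\tag{1.1}$$
where $\rho=\int f\,dv$ and $\bar\rho$ is its mean. The *profile* of a solution is $g(t,y,v)=f(t,y+tv,v)$.

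For the linearized equation near a Maxwellian plasma, $C^\infty$ data give decay of $\rho-\bar\rho$ faster than any power of $t$. We show that this is false for the nonlinear equation.

### Previous results

Mouhot and Villani [9] proved nonlinear damping for small analytic perturbations of stable equilibria. This was extended to Gevrey weights $e^{\lambda\langle\nabla\rangle^s}$ with $s>1/3$ in [2, 3], and to $s=1/3$ by Ionescu, Pausader, Wang and Widmayer [6]. Below that threshold, the following was known.

* Lin and Zeng [7] constructed undamped waves close to equilibrium in $H^r$, for $r<3/2$.
* Bedrossian [1] constructed arbitrarily long finite echo chains from Sobolev-small data, near special backgrounds. Zhao and Zi [11] proved finite-time norm inflation near the Maxwellian for a weakly collisional model.
* Zillinger [12] identified Gevrey 3 as the stability threshold of a linearized echo problem, in which the force still decays.
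* Luo [8] obtained the strongest infinite-time result at high regularity that I know of. He constructed a solution, small in a space just below Gevrey 3, whose profile diverges in $H^{1000}$. That profile converges in weighted $H^{18}$, so its density fluctuation is still $O(t^{-18})$.

### New results

Fix $N_0\ge3$, an integer $m_0\ge2$, $\lambda_0\ge0$ and $0<s<1/3$. Let $X$ be the real Banach space with norm
$$\|h\|_X=\sum_{j=0}^{m_0}\big\|\langle\nabla\rangle^{N_0}e^{\lambda_0\langle\nabla\rangle^s}(v^jh)\big\|_{L^2(\mathbb T\times\mathbb R)}.$$
The choice $\lambda_0=0$ gives Sobolev spaces. The cone $X_+=\{h\in X:h\ge0\}$ is a complete metric space.

**Theorem 1.** *Let $0\le\mu\in C^1(\mathbb R)$ satisfy $|\mu|+|\mu'|\lesssim\langle v\rangle^{-2}$. For $h$ in a dense $G_\delta$ subset of $X_+$, the solution of (1.1) with datum $\mu+h$ satisfies*
$$\limsup_{t\to\infty}\ t^p\|\rho(t)-\bar\rho\|_{L^\infty}=\infty\qquad\text{for every }p>3.\tag{1.2}$$

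With $\mu=0$, this is a statement about generic elements of the set of all nonnegative data in $X$.

**Corollary 2.** *(a) For these solutions, $\sup_t\|\langle v\rangle(g(t)-\mu)\|_{H^r}=\infty$ for every $r>3$.*

*(b) On $\mathbb T^d\times\mathbb R^d$, every nonnegative Schwartz equilibrium $\mu(v)$ has nonnegative perturbations satisfying (1.2) that are arbitrarily small in the $d$-dimensional analogue of $X$.*

*Proof.* (a) The $k$-th Fourier coefficient of $\rho(t)$ is $\hat g(t,k,kt)$. A uniform $H^r$ bound would make it $O(|kt|^{-r})$ for $k\neq0$.

(b) Take the datum $\mu+h(x_1,v_1)\nu(v_2,\dots,v_d)$, with $\nu$ a Gaussian of mass one. The $(x_1,v_1)$ marginal of the solution solves (1.1). ∎

Theorem 1 is false for $s=1/3$ and $\lambda_0>0$: by [6], all small perturbations of a Maxwellian plasma then have density fluctuation $O(e^{-ct^{1/3}})$. I do not claim that the exponent 3 in (1.2) is optimal, or that $\rho-\bar\rho$ fails to tend to zero.

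### Method

The key idea of [9] is to work in the frame of free transport and reduce the dynamics to a Volterra equation whose kernel concentrates at the echo times. There the kernel is bounded from above. Here we use it to get lower bounds.

Suppose that an open set of data is rapidly damped. We show that the echo kernel of any inhomogeneous limit profile amplifies by $\exp(T^{1/2-})$ at frequency $T^{3/2+}$. The Borsuk–Ulam theorem then produces two data in the open set whose solutions separate by an impossible amount.

Viewing echoes as a secondary linear instability comes from [1, 12]. Combining Baire's theorem with approximate null solutions is in the spirit of Hörmander's non-solvability argument [5]. The dimension count is inspired by non-selfadjoint spectral theory [4, 10]. The proof of Theorem 1 uses no result from these papers.

## 2. The setting

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb T\times\mathbb R)$. Put
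$$a^\sharp(t,y,v)=a(t,y+tv),\qquad \partial^t=\partial_v-t\partial_y.$$
Then $\partial_tg+E^\sharp\partial^tg=0$.

### 2.1. Baire reduction

Our data satisfy $|f|+|\nabla f|\lesssim\langle v\rangle^{-2}$. Since $E$ is bounded by the mass, the usual method of characteristics gives a unique global $C^1$ solution. On finite time intervals it depends continuously on the datum. Hence
$$\mathcal F_{p,M}=\{h\in X_+:\ \|\rho(t)-\bar\rho\|_\infty\le M\langle t\rangle^{-p}\text{ for all }t\ge0\}$$
is closed. By Baire's theorem, it suffices to show that it has empty interior in $X_+$ for all $p>3$ and $M>0$.

**Assume from now on that $\mathcal F_{p,M}$ contains a relatively open ball $\mathcal B$.** For $h\in\mathcal B$, the divergence-free vector field $E^\sharp\partial^t$ has size $O(\langle t\rangle^{1-p})$ and Lipschitz constant $O(\langle t\rangle^{2-p})$. Both are integrable in time. Its flows are therefore uniformly bi-Lipschitz, move points by $O(1)$, and converge to a homeomorphism as $t\to\infty$. In particular,
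$$|g|+|\nabla g|\lesssim\langle v\rangle^{-2},\qquad|\partial_tg|\lesssim\langle t\rangle^{1-p}\langle v\rangle^{-2}.\tag{2.1}$$
For two such solutions, Gronwall's lemma gives
$$\|\langle v\rangle^2(g-g')(t)\|_\infty\lesssim e^{Ct^2}\|(g-g')(0)\|_X.\tag{2.2}$$

Take $h_1\in\mathcal B$ and a maximum point $(x_0,v_0)$ of $\mu+h_1$. For small $c>0$,
$$h_*=h_1+c\,(2+\cos(x-x_0))\langle v-v_0\rangle^{-2m_0}$$
lies in $\mathcal B$, and $\mu+h_*$ has a unique maximum point. Let $\Gamma$ be the limit of the corresponding profile. It is the datum composed with a homeomorphism, so it also has a unique maximum point. Hence **$\Gamma$ is not independent of $y$**. It is Lipschitz, with $|\Gamma|+|\nabla\Gamma|\lesssim\langle v\rangle^{-2}$.

### 2.2. Parameters

Fix $\delta\in(0,1/12)$ so small that
$$\max\Big\{\big(\tfrac32+2\delta\big)s,\ \frac1{2(p-2)}\Big\}<\tfrac12-2\delta.\tag{2.3}$$
Let $T$ be large, and set
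$$r=\exp(-T^{1/2-2\delta}),\qquad \mathfrak s=\exp(T^{1/3}).$$
An *admissible pair* consists of the solutions $g^\pm$ with data $\mu+h_*\pm h$, where $\|h\|_X\le r^{1/2}$ and $h_*\pm h\ge0$. For large $T$ we have $h_*\pm h\in\mathcal B$.

All constants below are independent of $T$ and of the pair. All $o(\cdot)$ terms are uniform as $T\to\infty$.

Apply (2.2) up to time $T^{1/(4(p-2))}$ and (2.1) afterwards. By (2.3),
$$\|g^\pm(T)-\Gamma\|_\infty\lesssim T^{-1/4}.\tag{2.4}$$

### 2.3. The free ray transform

Let $F_k(v)=\frac1{2\pi}\int Fe^{-iky}dy$ and $\hat F(k,\eta)=\int F_ke^{-i\eta v}dv$. On modes $k\ne0$, let $\mathfrak t=\eta/k$ be the critical time, regarded as a Fourier multiplier. Let $P_I=\mathbf 1_I(\mathfrak t)$.

If $a\in L^2([0,T]\times\mathbb T)$ has zero mean in $x$, its *ray transform* is $A=\int_0^Ta^\sharp dt$. Fourier inversion gives $\hat A(k,kt)=2\pi a_k(t)/|k|$. Consequently
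$$P_IA=\int_Ia^\sharp dt,\qquad\partial^tA=(\mathfrak t-t)\partial_yA,\qquad\langle|D_y|A,A'\rangle=2\pi\iint a\,\overline{a'}\,dx\,dt.\tag{2.5}$$

### 2.4. The adjoint equation

For an admissible pair, write
$$u=g^+-g^-,\quad e=E^+-E^-,\quad G=\tfrac12(g^++g^-),\quad E=\tfrac12(E^++E^-),\quad B_t=E^\sharp\partial^t.$$
Then, exactly, $\partial_tu+B_tu+e^\sharp\partial^tG=0$.

A *source* is a real $C^1$ function $\varphi(t,x)$ with zero mean in $x$, supported in $T/2\le t\le T$. Given a source, we solve on $[0,T]$
$$\begin{gathered}(\partial_t+B_t)\psi=-w^\sharp,\qquad\psi(T)=0,\\ \partial_xw=\sigma(m-\bar m)+\varphi,\qquad m(t,x)=\int(\psi\,\partial^tG)(t,x-tv,v)\,dv.\end{gathered}\tag{2.6}$$
Here $\bar m$ is the $x$-mean of $m$, and $w$ has zero mean.

By characteristics, (2.6) is a linear Volterra equation for $w\in C([0,T]\times\mathbb T)$. Its Neumann series converges uniformly over admissible pairs, and $w\in C_tC^1_x$. Let $W$, $Z=\partial_yW$ and $\Phi$ be the ray transforms of $w$, $\partial_xw$ and $\varphi$.

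For fixed $T$, both $Z\in L^2$ and $\psi(0)\in L^2_{\rm loc}$ depend continuously on $(h,\varphi)$. They are **linear in $\varphi$ and even in $h$**, because $G$ and $E$ are symmetric in the pair.

We have $\frac d{dt}\langle u,\psi\rangle=-\sigma\int w\,\partial_xe\,dx-\int em\,dx=\sigma\int e\varphi\,dx$. Therefore
$$2\langle h,\psi(0)\rangle=-\sigma\int_0^T\!\!\int e\varphi\,dx\,dt.\tag{2.7}$$

The theorem rests on two propositions.

**Proposition A (amplification).** *For large $T$ there are a finite-dimensional Euclidean space $(\mathcal S,|\cdot|)$ of sources and a continuous real-linear map $\mathcal C:L^2\to\mathbb R^{n_c}$, with $n_c<\dim\mathcal S$, such that:*

1. *$\|\varphi\|_{C^1}\le T^{-1}\mathfrak s|\varphi|$ for $\varphi\in\mathcal S$;*
2. *for every admissible pair, if $\varphi\in\mathcal S$, $|\varphi|=1$ and $\mathcal CZ=0$, then $\|Z\|\ge\exp(cT^{1/2-\delta})$.*

**Proposition B (observability).** *There is a constant $C_0$ with the following property. If $\|\varphi\|_{C^1}\le T^{-1}\mathfrak s$ and $\|Z\|\ge T^2\mathfrak s$, then $\|Z\|\lesssim T\|\psi(0)\|<\infty$. Moreover, there is $\psi^{\rm lo}$ with*
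$$\|\psi^{\rm lo}\|_{H^1}\lesssim T^{3/2+\delta}\|\psi(0)\|,\qquad\|\psi(0)-\psi^{\rm lo}\|+\|\mathbf 1_{|v|>T^{C_0}}\psi^{\rm lo}\|=o(\|\psi(0)\|).$$

## 3. Proof of Theorem 1

Let $R=T^{C_0}$. Let $\chi_0$ be a Gevrey-2 cutoff, equal to 1 on $[-1,1]$ and supported in $(-2,2)$. Let $V$ be the space of real trigonometric polynomials on the periodic box $\mathbb T\times[-2R,2R]$ with frequencies at most $T^{3/2+2\delta}$. Give it the $L^2$ norm of the box.

Let $\Pi\psi$ be the orthogonal projection of $\chi_0(v/R)\psi(0)$ onto $V$. Under the hypotheses of Proposition B,
$$\|\Pi\psi\|\ge\tfrac12\|\psi(0)\|.\tag{3.1}$$

For $H$ in the closed unit ball $B_V$ of $V$, set $h=r\chi_0(v/R)H$. By (2.3),
$$\|h\|_X\le rT^C\exp\big(CT^{(3/2+2\delta)s}\big)\le r^{1/2}.$$
Since $h_*\gtrsim\langle v\rangle^{-2m_0}$, we also have $h_*\pm h\ge0$. So $h$ defines an admissible pair.

On the boundary of $B_V\times B_{\mathcal S}$, consider the map
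$$(H,\varphi)\longmapsto\Big(H-\frac{\Pi\psi}{1+\|\Pi\psi\|},\ \mathcal CZ\Big)\in V\times\mathbb R^{n_c}.$$
It is continuous and odd. Its domain is a sphere of dimension at least $\dim V+n_c$. By the Borsuk–Ulam theorem, it has a zero.

At that zero $\|H\|<1$, so $|\varphi|=1$. Both propositions therefore apply, and (3.1) gives
$$2\langle h,\psi(0)\rangle=\frac{2r\|\Pi\psi\|^2}{1+\|\Pi\psi\|}\gtrsim T^{-1}\exp\big(cT^{1/2-\delta}-T^{1/2-2\delta}\big).$$
By (2.7), the left side is $O(\mathfrak s)=O(\exp T^{1/3})$. This is a contradiction for large $T$. ∎

## 4. Proof of Proposition A

Set
$$L=\lceil T^{1/4}\rceil,\quad\varepsilon=T^{-1/4}\log T,\quad\varepsilon_1=T^{-1/4+\delta/4},\quad J=[T-T^{1-\delta},T].$$
Let $\mathcal H$ be the space of $L^2$ functions with spectrum in the convex cone $K=\{k>0,\ \eta/k\in J\}$.

We write $F^\flat$ for the convolution of $F$ in $v$ with $T\phi(Tv)$. Here $\phi$ is a fixed real Schwartz function of integral 1, with $\hat\phi$ supported in $[-\frac1{10},\frac1{10}]$.

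For $F=\Gamma$ or $F=G(T)$, let $b_n=\|\hat F(n,\cdot)\|_{L^1}$. Then $b_n^2\lesssim\|F_n\|_{L^2}\|F_n'\|_{L^2}$, so $\sum_{n\ge1}nb_n^2\lesssim1$. Hence
$$\sum_{n\ge1}\frac{b_n}n\lesssim1,\qquad\sum_{n>L}\frac{b_n}n\lesssim\frac1L,\qquad\sum_{n=1}^Lb_n\lesssim\sqrt{\log T}.\tag{4.1}$$
We use Young's inequality in the following form. An operator whose Fourier kernel is bounded by $c_{k-l}(\eta-\xi)$ has norm at most $\sum_n\|c_n\|_{L^1}$.

### 4.1. The dispersion relation of the echoes

For $|z|<1$, define
$$\mathcal G(z,v)=-2\pi\sigma\sum_{n\ge1}n\Gamma_n(v)z^n.$$
It is holomorphic in $z$, and Lipschitz in $v$ locally uniformly in $z$. By Cauchy–Schwarz,
$$|\mathcal G|\lesssim\langle v\rangle^{-2}|z|(1-|z|)^{-1/2}.\tag{4.2}$$
A *root* is a triple $(z,v,\kappa)$ with $\kappa>0$ and $\mathcal G(z,v)=\kappa^2$. Its *rate* is $\kappa\log(1/|z|)$. It is *simple* if $\partial_z\mathcal G(z,v)\ne0$.

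**Lemma 3.** *The rate attains a maximum $\lambda_*>0$. There is $\lambda_1\in(0,\lambda_*)$ such that all roots of rate at least $\lambda_1$ are simple.*

*Proof.* For some $v$, the function $\mathcal G(\cdot,v)$ is nonconstant. It vanishes at 0, so roots exist by the open mapping theorem. By (4.2), the roots of rate at least $c$ form a compact set for each $c>0$. So the maximum is attained.

Suppose $\partial_z\mathcal G=0$ at a maximizing root. The set where $\mathcal G(\cdot,v)$ is real then contains two smooth curves through $z$ with distinct tangents. One of them is transversal to the circle of radius $|z|$. Along it, $\kappa$ is stationary to first order and $\log(1/|z|)$ is not. This contradicts maximality. Compactness now gives $\lambda_1$. ∎

Fix a nondegenerate compact interval $\Lambda\subset(\lambda_1,\lambda_*)$. We will choose $\gamma_0\in\Lambda$ in §4.2. Put
$$\gamma=\gamma_0T^{-1/2},\quad\omega(\tau)=\tau_+e^{-\gamma\tau},\quad Q(k,a)=k^{-1}\omega(a/k),\quad q_n(k,\eta)=2\pi Q(k,n\eta/k).$$
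For $k,a>0$ we have $Q=(\gamma^2a)^{-1}x^2e^{-x}$, where $x=\gamma a/k$. So for $a\asymp nT$ and all $k>0$,
$$Q\lesssim\frac1n,\qquad|\partial_aQ|\lesssim\frac1{n^2T},\qquad|\partial_kQ|+\frac ak|\partial_aQ|\lesssim\frac1{n^2\sqrt T}.\tag{4.3}$$
On $K$ this gives
$$|q_n|\lesssim n^{-1},\qquad|\partial_kq_n|+T|\partial_\eta q_n|\lesssim n^{-2}T^{-1/2}.\tag{4.4}$$

The model echo operator $\mathcal M:\mathcal H\to L^2$ is
$$\mathcal MY=\sum_{n=1}^L\Gamma_n^\flat(v)e^{iny}q_n(D)Y.$$
The symbol associated with $1+\sigma\mathcal M$ is
$$\mathcal D(y,v,k,\eta)=1+\sigma\sum_{n\ge1}q_n\Gamma_ne^{iny}=1-\kappa^{-2}\mathcal G\big(e^{-\gamma\sqrt{\mathfrak t}/\kappa+iy},v\big),\qquad\kappa=\frac k{\sqrt{\mathfrak t}}.$$

### 4.2. The constraints

We first choose $\gamma_0$ so that $\mathcal D$ is rarely small. Treat $k>0$ as a real variable, and let
$$\Sigma=\{(y,v,k,\eta):\ |\mathfrak t-T|\le2T^{1-\delta},\ |\mathcal D|\le2\varepsilon_1\}.$$
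By (4.2), on $\Sigma$ the pair $(\kappa,v)$ stays in a fixed compact subset of $(0,\infty)\times\mathbb R$. Also $\gamma\sqrt{\mathfrak t}=\gamma_0+o(1)$. By Lemma 3 and compactness, $|\partial_z\mathcal G|\ge c$ at the corresponding points $z$.

For fixed $(\kappa,v,\mathfrak t)$, these points are thus covered by boundedly many discs on which $\mathcal G(\cdot,v)$ is uniformly bi-Lipschitz. So they fill an area $O(\varepsilon_1^2)$, and the corresponding set of $(\gamma_0,y)\in\Lambda\times\mathbb T$ has measure $O(\varepsilon_1^2)$.

Since $dk\,d\eta=\kappa\mathfrak t\,d\kappa\,d\mathfrak t$, Fubini's theorem gives $\gamma_0\in\Lambda$, independent of the pair, with
$$|\Sigma|\lesssim\varepsilon_1^2T^{2-\delta}=T^{3/2-\delta/2}.\tag{4.5}$$
Fix this $\gamma_0$.

Take a smooth partition $\sum_\alpha\chi_\alpha(k,\eta)^2=1$, obtained by rescaling the integer translates of one function. The $\chi_\alpha$ are supported in boundedly overlapping rectangles of size $2L\times2LT$. In each rectangle that meets $K$, choose a point $(k_\alpha,\eta_\alpha)\in K$. Put
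$$\mathcal D_\alpha=\mathcal D(\cdot,\cdot,k_\alpha,\eta_\alpha),\qquad Y_\alpha=\chi_\alpha(D)Y,\qquad\mathcal L=\tfrac{2\pi}{4L}\mathbb Z\times\tfrac{2\pi}{4LT}\mathbb Z\subset\mathbb T\times\mathbb R.$$
We impose two families of linear conditions on $Y\in\mathcal H$.

* **(C1)** $Y_\alpha(y,v)=0$ whenever $(y,v)\in\mathcal L$ and $|\mathcal D_\alpha(y,v)|\le\varepsilon_1$.
* **(C2)** The $k$-th Fourier coefficient $Y_k(v)$ vanishes whenever $v\in\frac{2\pi}{kT}\mathbb Z$ and $k^2\langle v\rangle\le L$.

These are point values of band-limited functions, so they are continuous on $\mathcal H$.

To a condition in (C1), associate the product of its rectangle and its lattice cell. This set has volume comparable to 1. On it $k\asymp\sqrt T$, the variable $\mathfrak t$ varies by $O(T^{3/4})$, and $\mathcal D$ varies by $O(T^{-1/4})$. It is therefore contained in $\Sigma$. By (4.5), (C1) has $O(T^{3/2-\delta/2})$ conditions.

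The number of conditions in (C2) is $O(\sum_{k\le\sqrt L}TL/k)=O(T^{5/4}\log T)$.

Write $\tilde Z=e^{-\gamma(T-\mathfrak t)}Z$, and likewise $\tilde\Phi$. A subscript $+$ denotes the part with $k>0$. Define $\mathcal CZ$ to be the list of real and imaginary parts of the values in (C1) and (C2), for
$$Y=P_J\tilde Z_+.$$
Then
$$n_c\lesssim T^{3/2-\delta/2}.\tag{4.6}$$

**Lemma 4.** *If $Y\in\mathcal H$ satisfies (C1), then $\|(1+\sigma\mathcal M)Y\|\ge\frac12\varepsilon_1\|Y\|$.*

*Proof.* For $n\ge1$ and $|\zeta|\le T$, the $\ell^2_\alpha$ norm of $\chi_\alpha(l+n,\xi+\zeta)-\chi_\alpha(l,\xi)$ is $O(n/L)$. By Minkowski's and Young's inequalities, with (4.1) and (4.4),
$$\Big(\sum_\alpha\|\chi_\alpha(D)\mathcal MY-\mathcal MY_\alpha\|^2\Big)^{1/2}\lesssim\frac1L\sum_{n\le L}b_n\|Y\|\lesssim\varepsilon\|Y\|.$$
Let $\mathcal D'_\alpha=1+\sigma\sum_{n\le L}q_n(k_\alpha,\eta_\alpha)\Gamma_n^\flat e^{iny}$. By (4.4),
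$$\|(1+\sigma\mathcal M)Y_\alpha-\mathcal D'_\alpha Y_\alpha\|\lesssim LT^{-1/2}\|Y_\alpha\|.$$
Moreover $|\mathcal D_\alpha'-\mathcal D_\alpha|\lesssim\varepsilon$, because $|\Gamma_n|\lesssim1/n$ and $|\Gamma_n-\Gamma_n^\flat|\lesssim1/T$.

Both $Y_\alpha$ and $\mathcal D'_\alpha Y_\alpha$ have spectrum in a rectangle with sides less than $4L$ and $4LT$. By the sampling theorem, their $L^2$ norms equal the same constant times their $\ell^2(\mathcal L)$ norms. So (C1) gives
$$\|\mathcal D'_\alpha Y_\alpha\|\ge(\varepsilon_1-C\varepsilon)\|Y_\alpha\|.$$
Sum the squares over $\alpha$ and use $\varepsilon=o(\varepsilon_1)$. ∎

### 4.3. The sources

**Lemma 5.** *There is a space $\mathcal S$ of sources with $\dim\mathcal S\gtrsim T^{3/2}$, normed by $|\varphi|=\|\tilde\Phi_+\|$, which satisfies part 1 of Proposition A. For $\varphi\in\mathcal S$ we have $\tilde\Phi_+\in\mathcal H$, and*
$$|\langle(1+\sigma\mathcal M)Y,\tilde\Phi_+\rangle|\lesssim T^{-1/2}\|Y\|\,|\varphi|\qquad\text{for all }Y\in\mathcal H.$$

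*Proof.* Let $(z_*,v_*,\kappa_*)$ be a root of maximal rate. Since it is simple, it continues to a Lipschitz family of roots $z(\kappa,v)$, for $(\kappa,v)$ in a small rectangle $I_1\times I_2$ around $(\kappa_*,v_*)$.

For integers $j$ with $\kappa_j=j/\sqrt T\in I_1$, put $\theta_j(v)=e^{\gamma_0/\kappa_j}z(\kappa_j,v)$. Since $\max\Lambda<\lambda_*$, we can fix the rectangle so that $|\theta_j|\le\theta$ for a constant $\theta\in(0,1)$. By construction,
$$1+\sigma\sum_{n\ge1}q_n(j,jT)\Gamma_n\theta_j^n=0\quad\text{on }I_2.\tag{4.7}$$

Choose a real $\chi\in C_c^\infty(I_2)$ equal to 1 on an interval of some length $2\pi/\omega_0$. Let $p_j(v)=\sum_ac_{j,a}e^{i\omega_0av}$, with arbitrary complex coefficients. The sum runs over the integers $a$ with $\omega_0a\in[(j-\frac23)T,(j-\frac13)T]$. Define
$$\tilde\Phi_+=\sum_jF^j,\qquad F^j=\sum_{\nu=0}^Le^{i(j+\nu)y}\,\big(\chi\,\bar\theta_j^{\,\nu}\big)^\flat p_j,\qquad\tilde\Phi=2\operatorname{Re}\tilde\Phi_+.$$

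The $\eta$-spectrum of $F^j$ lies in the strip $(j-1)T<\eta<jT$. This remains true after multiplication by any $\overline{\Gamma_n^\flat}$. So different values of $j$ contribute orthogonally in all that follows.

We have $|(\chi\bar\theta_j^\nu)^\flat|\lesssim\theta^\nu\langle v\rangle^{-2}$. Using the term $\nu=0$ for the lower bound, we get $\|F^j\|^2\asymp\sum_a|c_{j,a}|^2$. The dimension is therefore $\gtrsim\sqrt T\cdot T$.

The Fourier transform of $\tilde\Phi$ is smooth in $\eta$. It and its first derivative are $O(T^C|\varphi|)$. It is supported where $|k|\asymp\sqrt T$ and $T-CT^{3/4}\le\mathfrak t\le T$. Hence $\tilde\Phi_+\in\mathcal H$, and
$$\varphi_k(t)=\frac{|k|}{2\pi}e^{\gamma(T-t)}\widehat{\tilde\Phi}(k,kt)$$
defines a source with $\|\varphi\|_{C^1}\le\exp(CT^{1/4})|\varphi|$.

It remains to estimate the part of $(1+\sigma\mathcal M^*)F^j$ with spectrum in $K$. In the $j$-th strip, the condition $(k,\eta)\in K$ forces $k\ge j$. So only the modes $k=j+\nu$ with $0\le\nu\le L$ matter. Such a mode equals
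$$(\chi\bar\theta_j^\nu)^\flat p_j+\sigma\sum_{n=1}^{L-\nu}q_n(j+\nu,D_v)\Big[\overline{\Gamma_n^\flat}\,(\chi\bar\theta_j^{\nu+n})^\flat p_j\Big].$$
Replace $q_n(j+\nu,D_v)$ by $q_n(j,jT)$ using (4.4), remove the mollifications, and extend the sum to all $n\ge1$. The total error in $L^2$ is
$$O\big((1+\nu)\theta^\nu T^{-1/2}+\theta^L\big)\|F^j\|.$$
What remains vanishes, by the complex conjugate of (4.7). Summing the squares over $\nu$ and $j$ proves the lemma. ∎

By (4.6), $n_c<\dim\mathcal S$ for large $T$.

### 4.4. Reduction to the model

**Lemma 6.** *Suppose $\varphi\in\mathcal S$, $\mathcal CZ=0$ and $\|Z\|\le\exp(\gamma T^{1-\delta}/2)$. Then $Y=P_J\tilde Z_+$ satisfies*
$$\|(1+\sigma\mathcal M)Y-\tilde\Phi_+\|\lesssim\varepsilon\|Y\|+o(1).$$

*Proof.* **Step 1: free transport and a frozen profile.** Let $J_0=[T/2,T]$. By (2.5),
$$\ell(t):=e^{-\gamma(T-t)}\|\partial^tP_{\ge t}W\|=\|\omega(\mathfrak t-t)\tilde Z\|.$$
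Hence $\|\ell\|_{L^2_t}\lesssim T^{3/4}\|\tilde Z\|$.

We have $(\partial_t+B_t)(\psi-P_{\ge t}W)=-B_tP_{\ge t}W$. So for $t\in J_0$,
$$e^{-\gamma(T-t)}\|\psi(t)-P_{\ge t}W\|\lesssim T^{-3}\int_t^Te^{-\gamma(\tau-t)}\ell(\tau)\,d\tau.$$

We make two replacements in the formula for $m$. We measure the errors in $e^{-\gamma(T-t)}m$ in $L^2(J_0\times\mathbb T)$.

* Replace $\psi$ by $P_{\ge t}W$. Since $|\partial^tG|\lesssim T\langle v\rangle^{-2}$, the error is $O(T\cdot T^{-3}\cdot T^{1/2}\cdot T^{3/4})\|\tilde Z\|$.
* Integrate by parts to move $\partial^t$ onto $P_{\ge t}W$, and replace $G(t)$ by $G(T)$. By (2.1), the error is $O(T^{-1}\cdot T^{3/4})\|\tilde Z\|$.

Taking ray transforms in (2.6) now gives
$$P_{J_0}\big(\tilde Z+\sigma\mathcal K_{G(T)}\tilde Z\big)=\tilde\Phi+O(T^{-1/4}\|\tilde Z\|),$$
where, for $k\ne0$,
$$\widehat{\mathcal K_FA}(k,\eta)=\frac1{|k|}\sum_{l\ne0}\int\omega\Big(\frac\xi l-\frac\eta k\Big)\hat F(k-l,\eta-\xi)\hat A(l,\xi)\,d\xi.$$
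The Fourier transform of $\omega$ is $(\gamma+i\vartheta)^{-2}$. Thus, on nonzero modes,
$$\mathcal K_F=|D_y|^{-1}\int(\gamma+i\vartheta)^{-2}e^{-i\vartheta\mathfrak t}Fe^{i\vartheta\mathfrak t}\,d\vartheta,\qquad\|\mathcal K_F\|\lesssim\sqrt T\,\|F\|_\infty.$$
We may therefore replace $G(T)$ by $F=G(T)^\flat$, at a cost $O(T^{-1/2})$ in operator norm. We may also replace $\tilde Z$ by $P_J\tilde Z$, since the difference has norm at most $\exp(-\gamma T^{1-\delta}/2)$.

The kernel is now supported in $|\eta-\xi|\le T/10$, while $|\eta|,|\xi|\ge T/2$. Hence $k$ and $l$ have the same sign, and
$$Y+\sigma P_{J_0}\mathcal K_FY=\tilde\Phi_++O(T^{-1/4}\|Y\|)+o(1).\tag{4.8}$$
Put $n=k-l$, $\zeta=\eta-\xi$ and $\tau=\xi/l\in J$. The kernel is $Q(k,n\tau-\zeta)\hat F(n,\zeta)$. It vanishes for $n<0$.

**Step 2: the term $n=0$.** Before the projection $P_{J_0}$, this term multiplies $Y_k(v)$ by
$$d_k(v)=\frac1{k^2}\int\frac{F_0'(v')}{v-v'-i\gamma/k}\,dv',\qquad|d_k(v)|\lesssim\frac{\log(kT)}{k^2\langle v\rangle}.$$
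Both $Y_k$ and $d_kY_k$ have spectrum in $[0,kT]$. Sampling on $\frac{2\pi}{kT}\mathbb Z$ and using (C2) gives $\|d_kY_k\|\lesssim\varepsilon\|Y_k\|$. This step is why no Penrose stability condition is needed.

**Step 3: the terms $n\ge1$.** We may drop $P_{J_0}$. Indeed, $\eta/k\le\tau\le T$ always holds, and if $\eta/k<T/2$ then $Q\lesssim n^{-1}e^{-c\sqrt T}$.

By (4.3),
$$|Q(l+n,n\tau-\zeta)-Q(l,n\tau)|\lesssim\frac{|\zeta|}{n^2T}+\frac1{n\sqrt T}.$$
Also $\int|\zeta\hat F(n,\zeta)|\,d\zeta\lesssim\sqrt T$, by Cauchy–Schwarz. So by (4.1), replacing the first $Q$ by the second costs $O(T^{-1/2})$ in operator norm.

The resulting operator is $\sum_{n\ge1}F_ne^{iny}q_n(D)$. Discarding $n>L$ costs $O(1/L)$, by (4.1). Replacing $F_n$ by $\Gamma_n^\flat$ costs $O(T^{-1/4}\sum_{n\le L}1/n)=O(\varepsilon)$, by (2.4). This leaves $\mathcal M$, and (4.8) gives the lemma. ∎

### 4.5. Conclusion

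Suppose $|\varphi|=1$, $\mathcal CZ=0$ and $\|Z\|\le\exp(\gamma T^{1-\delta}/2)$. Lemmas 4 and 6 give $\|Y\|\lesssim1/\varepsilon_1$. Pair the estimate of Lemma 6 with $\tilde\Phi_+$ and use Lemma 5:
$$1=\|\tilde\Phi_+\|^2\lesssim\varepsilon\|Y\|+o(1)\lesssim\varepsilon/\varepsilon_1+o(1)=o(1).$$
This is impossible. Since $\gamma T^{1-\delta}\asymp T^{1/2-\delta}$, Proposition A follows. ∎

## 5. Proof of Proposition B

### 5.1. The ray transform along the true flow

Let $U(t,\tau)$ be the propagator of $\partial_t+B_t$. As in §2.1, it is unitary on $L^2$, is uniformly bounded on $H^1$, and moves points by $O(1)$.

If $A$ is the ray transform of $a$, put $R_IA=\int_IU(T,\tau)a^\sharp(\tau)\,d\tau$. Then
$$\psi(t)=U(t,T)R_{[t,T]}W.$$
For $I=[t_0,t_1]$ and $t_2\ge t_1$, Duhamel's formula gives
$$U(t_2,T)R_IA=P_IA-\int_{t_0}^{t_2}U(t_2,\tau)B_\tau P_{I\cap[0,\tau]}A\,d\tau.\tag{5.1}$$
By (2.5), the integrand has norm $\lesssim\langle\tau\rangle^{-p}(\tau-t_0)\|\partial_yP_{I\cap[0,\tau]}A\|$.

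Divide $[0,T]$ into the blocks $I_1=[0,1]$ and $I_S=[S/2,S]\cap[0,T]$, for $S=2,4,8,\dots$. Put
$$\|A\|_S^2=\|A\|^2+S^{-1}\||D_y|^{1/2}A\|^2.$$
We claim that for intervals $I\subset I_S$,
$$\|R_IA\|\lesssim\|P_IA\|_S.\tag{5.2}$$
Suppose first that $A$ has frequencies $|k|\le2^iS$, with $i\ge0$. Cut $I$ into $\lceil2^{i/2}\rceil$ equal intervals $I'$. Formula (5.1) with $t_2=\sup I'$ gives $\|R_{I'}A\|\lesssim\|P_{I'}A\|$. Hence $\|R_IA\|\lesssim2^{i/4}\|P_IA\|$. A dyadic decomposition in $k$ and Cauchy–Schwarz give (5.2).

The same statements hold for the operators $B^\pm$, $U^\pm$, $R^\pm$ built from $E^\pm$.

### 5.2. The size of $\psi(0)$

Let
$$N(t_0)=\mathfrak s+\|P_{\ge t_0}W\|+\sup_{t_0\le t\le T}\|\psi(t)\|,\qquad N=N(0).$$
These quantities are finite, by (5.1). By (2.1), $\|m(t)\|_{L^2_x}\lesssim\langle t\rangle\|\psi(t)\|$. Thus (2.5) and (2.6) give the first of the bounds
$$\||D_y|^{1/2}P_{[t_0,\tau]}Z\|\lesssim\langle\tau\rangle^{3/2}N(t_0),\qquad\|P_{[t_0,\tau]}Z\|\lesssim\langle\tau\rangle N(t_0).\tag{5.3}$$
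The second follows from the interpolation inequality $\|\partial_yA\|\le\|A\|^{1/3}\||D_y|^{3/2}A\|^{2/3}$.

By (5.1), for $t\ge t_0$,
$$\big|\|\psi(t)\|-\|P_{\ge t}W\|\big|\lesssim N(t_0)\int_{t_0}^\infty\langle\tau\rangle^{2-p}d\tau.$$
Since $p>3$, we can fix $t_0$, independent of $T$, such that $N(t_0)\lesssim\mathfrak s+\|\psi(t_0)\|$.

For $t\le t_0$ the source vanishes, so
$$\|P_{\le t}Z\|^2\lesssim\int_0^t\|\psi(\tau)\|^2d\tau,\qquad\|\psi(t)\|\le\|\psi(0)\|+C\|P_{\le t}Z\|.$$
Gronwall's lemma now gives $N\lesssim\mathfrak s+\|\psi(0)\|$. By hypothesis and (5.3), $T^2\mathfrak s\le\|Z\|\lesssim TN$. Therefore
$$\mathfrak s\lesssim N/T,\qquad N\asymp\|\psi(0)\|,\qquad\|Z\|\lesssim T\|\psi(0)\|.\tag{5.4}$$

We also need a crude derivative bound. By (5.3),
$$\|P_{I_S}W\|_S\lesssim N,\qquad\|P_{I_S}Z\|_S\lesssim SN.$$
So (5.2) gives $\|R_{[\tau,T]}Z\|\lesssim TN$ for all $\tau$. Differentiating along characteristics, we find
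$$\partial^t\psi(t)=\int_t^T\mathcal J(\tau)\,U(t,\tau)(\partial_xw)^\sharp(\tau)\,d\tau.$$
Here $\mathcal J$ is the Jacobi field: $\mathcal J''=(\partial_xE)\mathcal J$, $\mathcal J(t)=0$, $\mathcal J'(t)=1$. Since $\int\langle\tau\rangle\|\partial_xE\|_\infty d\tau\lesssim1$, we have $|\mathcal J'|\lesssim1$. An integration by parts in $\tau$ gives
$$\|\partial^t\psi(t)\|\lesssim T^2N.\tag{5.5}$$

### 5.3. An averaging estimate

**Lemma 7.** *Let $a\in L^2(I_S\times\mathbb T)$ be real with zero mean in $x$, and let $A$ be its ray transform. Then*
$$\Big|\iint ma\,dx\,dt\Big|\lesssim S\big(\log T+S^{-2}T^2\big)N\|A\|_S.$$

*Proof.* The integral is the average over both signs of $\int\langle\psi,a^\sharp\partial^tg^\pm\rangle dt$. We treat the plus sign.

Let $\Theta_t$ be the flow of $B^+$ with $\Theta_T=\mathrm{id}$, and let $\beta(t)=(\partial^tg^+)\circ\Theta_t$. Then $\partial_t\beta=-(\partial_yg^+)\circ\Theta_t$. So on $I_S$,
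$$|\beta|\lesssim S\langle v\rangle^{-2},\qquad|\partial_t\beta|\lesssim\langle v\rangle^{-2}.\tag{5.6}$$
Integration by parts in $t$, together with (5.2), gives for every interval $I\subset I_S$
$$\Big\|\int_I\beta\,(a^\sharp\circ\Theta_t)\,dt\Big\|\lesssim S\|P_IA\|_S.\tag{5.7}$$

We must bound $\int\langle\psi\circ\Theta_t,\beta\,(a^\sharp\circ\Theta_t)\rangle dt$. With $t_1=\sup I_S$, we have
$$\psi(t)\circ\Theta_t=\psi(t_1)\circ\Theta_{t_1}-\int_t^{t_1}\big((B^+-B)\psi\big)\circ\Theta_\tau\,d\tau+R^+_{[t,t_1]}W.\tag{5.8}$$
By (5.5), the integrand has norm $O(S^{-3}T^2N)$. By (5.7) and Fubini's theorem, the first two terms of (5.8) contribute $O(S(1+S^{-2}T^2)N\|A\|_S)$.

For the last term we use the Rademacher–Menshov decomposition. Bisect $I_S$ repeatedly until the intervals have length at most $1/S$. This takes $O(\log T)$ generations. The triangle $\{t<\tau\}$ splits into products $I\times I'$ of sibling intervals, together with small triangles over the finest intervals.

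By (5.2), (5.7) and Cauchy–Schwarz, each generation contributes at most
$$CS\sum\|P_IA\|_S\|P_{I'}W\|_S\lesssim SN\|A\|_S.$$
By (5.2), (5.6) and (2.5), the small triangles contribute at most
$$CS\sum_I\|P_IW\|_S\,|I|^{1/2}\|a\|_{L^2(I\times\mathbb T)}\lesssim S^{1/2}N\|a\|_{L^2}\lesssim SN\|A\|_S.\qquad∎$$

### 5.4. Localization in frequency

Let $\Omega=T^{3/2+\delta}$. Split $W=W^{\rm lo}+W^{\rm hi}$, where $W^{\rm lo}$ is the part with $\max(|k|,|\eta|)\le\Omega$. On the spectrum of $P_{I_S}W^{\rm hi}$ we have $|k|>\Omega/S$.

Apply Lemma 7 with $A=|D_y|^{-3}\partial_yP_{I_S}W^{\rm hi}$, which satisfies $\|A\|_S\lesssim(S/\Omega)^2N$. By (2.5) and (2.6),
$$\|P_{I_S}W^{\rm hi}\|^2=\langle|D_y|Z,A\rangle\lesssim\frac{S^3}{\Omega^2}\Big(\log T+\frac{T^2}{S^2}\Big)N^2+\mathfrak sN\lesssim T^{-2\delta}(\log T)N^2.$$
There are $O(\log T)$ blocks, so $\|W^{\rm hi}\|=o(N)$.

Define $\psi^{\rm lo}=U(0,T)R_{[0,T]}W^{\rm lo}$. By (5.1), interpolation and (5.3),
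$$\|\psi(0)-\psi^{\rm lo}\|\lesssim\|W^{\rm hi}\|+\|W^{\rm hi}\|^{1/3}N^{2/3}\int_0^\infty\langle\tau\rangle^{2-p}d\tau=o(N).$$
Next, $\|\partial^\tau P_{\le\tau}W^{\rm lo}\|\lesssim\langle\tau\rangle^2N$ and $|\nabla E^\sharp|\lesssim\langle\tau\rangle^{1-p}$. So (5.1) also gives
$$\|\psi^{\rm lo}\|_{H^1}\lesssim\Omega N+\int_0^T\langle\tau\rangle^{-p}(\langle\tau\rangle+\Omega)\langle\tau\rangle^2N\,d\tau\lesssim\Omega N.$$

### 5.5. Localization in velocity

The coefficient $m_k(t)$ is the average over both signs of
$$\frac1{2\pi}\iint(\psi\circ\Theta_t)\,\beta\,e^{-ikx(t)}\,dy\,dv.$$
Here $x(t)$ is the physical position along the characteristic, so $|\dot x|\lesssim\langle v\rangle$. Differentiate in $t$, using (5.5), (5.6), (5.8) and $\|w(t)\|_{L^2_x}\lesssim TN$. This gives
$$|w_k|+|\partial_tw_k|\lesssim T^CN\qquad\text{for }|k|\le\Omega.$$
Now, for $\tau\le T$,
$$P_{\le\tau}W^{\rm lo}=\sum_{0<|k|\le\Omega}e^{iky}\int_0^{\min(\tau,\Omega/|k|)}w_k(t)e^{iktv}\,dt.$$
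Applying $\partial^\tau$ inserts the factor $ik(t-\tau)$. One integration by parts in $t$ bounds both expressions pointwise by $T^CN/|v|$, with a larger $C$.

The flow moves $v$ by $O(1)$. So (5.1) gives $|\psi^{\rm lo}|\lesssim T^CN/|v|$ for $|v|$ larger than a fixed constant. With $C_0=2C+1$, we obtain $\|\mathbf 1_{|v|>T^{C_0}}\psi^{\rm lo}\|=o(N)$.

Together with (5.4) and §5.4, this proves Proposition B and completes the proof of Theorem 1. ∎
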